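\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{exa}[lem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Long-term behaviour of a sinking ball]{Long-term behaviour of a ball sinking in a viscous fluid: Optimal polynomial convergence to a contact equilibrium}
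\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q35, 74F10, 76D05, 76D08, 35B40}
\keywords{Fluid-rigid body interaction, Navier-Stokes equations, lubrication, degenerate equilibria, long-term behaviour, optimal decay rates}

\begin{document}

\begin{abstract}
We determine the long-term behaviour of a heavy rigid ball in a convex container filled with an incompressible Navier-Stokes fluid, in two and three dimensions and for weak solutions of arbitrary energy. The ball settles at the bottom, and the gap closes according to the law of lubrication theory, with the exact constant. If the bottom has positive curvature, the system converges to its rest state at a polynomial rate, and we find the optimal exponent. It depends only on the curvatures of the ball and of the bottom. For a ball of radius $r$ in a round container of radius $L$, the optimal rate for the energy is $t^{-\min\{2,6r/L\}}$ in the plane and $t^{-4r/L}$ in space.
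\end{abstract}

\maketitle

\section{Introduction}

A ball sinking in a closed vessel is one of the basic examples of \emph{fluid-structure interaction}. Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be the container. The ball $B(G)$ has centre $G$, radius $1$ and constant density $\rho_s>1$. The fluid has density $1$ and viscosity $\nu>0$, and it fills $F(G):=\Omega\setminus\overline{B(G)}$. Under gravity $g>0$ the motion is governed by the \emph{fluid-ball system}
\begin{equation}\label{eq:FB}\tag{FB}
\left\{
\begin{aligned}
\partial_t u+u\cdot\nabla u+\nabla p&=\nu\Delta u-ge_d,\quad \dv u=0,&&\text{ in }F(G),\\
u&=0,&&\text{ on }\partial\Omega,\\
u&=\dot G+\omega\times(x-G),&&\text{ on }\partial B(G),\\
\rho_s|B|\,\ddot G&=\textstyle\int_{\partial B(G)}\mathbb T\,(x-G)-\rho_s|B|\,ge_d,\\
J\dot\omega&=\textstyle\int_{\partial B(G)}(x-G)\times\mathbb T\,(x-G).
\end{aligned}
\right.
\end{equation}
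Here $\mathbb T=\nu(\nabla u+\nabla u^\top)-p\,\mathrm{Id}$, $J$ is the moment of inertia, and the cross products have their usual meaning for $d=2$. We write $W:=(\rho_s-1)g|B|$ for the apparent weight of the ball.

Weak solutions were constructed in \cite{DE:99,CST:00,GLS:00,SST:02,Fei:03}, and strong solutions in \cite{Tak:03}. The no-slip condition has a well-known consequence: the ball does not reach the wall in finite time. This was proved by Hesla \cite{Hes:05} and Hillairet \cite{Hil:07} for a disc, and by Hillairet and Takahashi \cite{HT:09} for a ball above a plane; see \cite{GVH:10} for the role of the regularity of the boundary.

Much less is known about the limit $t\to+\infty$. Feireisl and Ne\v{c}asov\'a \cite{FN:11} showed that a body under gravity approaches a static state, in a qualitative sense. Convergence to rest without external forces is studied in \cite{BFRZ:24}. The decay rates that we know of, for instance those of \cite{EHL:14,EMT:23,MT:23}, concern bodies without apparent weight, in the whole space or away from the wall. For a heavy ball the rest state is a configuration of \emph{contact}, where the fluid domain has a cusp and the friction is infinite. Lubrication theory \cite{Bre:61,GCB:67,Cox:74,JO:81} predicts this friction, and it has been justified for the stationary Stokes problem \cite{HK:15}. To our knowledge it has remained open how fast solutions of \eqref{eq:FB} converge, and whether they follow the lubrication law for large times.

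In this article we answer both questions. Our approach comes from the work of Binz \cite{Bin:26} on the coupled atmosphere-ocean system. There a coupling condition which degenerates at equilibrium slows a parabolic system down to a polynomial rate, and the optimal rate is found without a gradient structure or a spectral gap.

\subsection{Main results}

Throughout we assume:
\begin{equation}\label{eq:Omega}\tag{$\Omega$}
\text{$\Omega$ is bounded, smooth and convex, and its principal curvatures lie in $[0,1)$.}
\end{equation}
The last condition says that the wall is less curved than the ball. We normalise $\min_{\overline\Omega}x_d=0$. The \emph{gap} and the set of admissible centres are
\[
h(G):=\dist(G,\partial\Omega)-1,\qquad \cG:=\{G\in\Omega\colon h(G)>0\}.
\]
For small $h$ there is a unique wall point nearest to $G$. We denote by $k$ the identity minus the shape operator of the wall at this point. It is a positive definite operator on the tangent space.

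We extend $u$ to the ball by the rigid velocity and put $\rho:=1+(\rho_s-1)\mathbf 1_{B(G)}$. The \emph{kinetic energy}, the \emph{total energy} and the \emph{dissipation} are
\[
\rK:=\frac12\int_\Omega\rho|u|^2,\qquad \rE:=\rK+W(G_d-1),\qquad \rD:=\nu\int_\Omega|\nabla u|^2 .
\]
Thus $\rE\ge0$, with equality exactly when the system is at rest and the ball lies on the bottom. By a \emph{solution} we mean a weak solution of Leray-Hopf type, see Definition~\ref{def:weak}. No smallness or symmetry is assumed.

\begin{theoremA}[Sedimentation law]\label{thm:A}\mbox{}\\
Every solution of \eqref{eq:FB} is global and satisfies $\rE(t)\to0$ as $t\to+\infty$. Moreover, with $k=k(G(t))$,
\[
k^3\,t^2h(t)\to\frac{72\pi^2\nu^2}{W^2}\quad\text{if }d=2,\qquad
\frac{\log(1/h(t))}{t\,\tr k\,\sqrt{\det k}}\to\frac{W}{12\pi\nu}\quad\text{if }d=3 .
\]
\end{theoremA}

The absence of collisions and the approach to the bottom are in line with \cite{Hil:07,HT:09,FN:11}. The new part is the exact asymptotics of the gap.

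Theorem~\ref{thm:A} might suggest that the three-dimensional system converges exponentially. This is not so, because the thin film also hinders the ball from sliding to the lowest point. Assume that the principal curvatures $\kappa_1,\dots,\kappa_{d-1}$ at a lowest point of $\overline\Omega$ are positive. By convexity this point is unique. We take it as the origin, choose the horizontal axes along the principal directions, and write $X:=(G_1,\dots,G_{d-1})$. With $k_j:=1-\kappa_j$ we define
\begin{equation}\label{eq:gamma}
\gamma_j:=\kappa_j\Bigl(1+\frac{2k_j}{k_1+\dots+k_{d-1}}\Bigr),\qquad
\gamma:=\min_j\gamma_j,\qquad
\gamma_*:=\begin{cases}\min\{\gamma,1\},&d=2,\\ \gamma,&d=3.\end{cases}
\end{equation}
For $d=2$ this is $\gamma=3\kappa_1$, and we put $h_\infty:=72\pi^2\nu^2k_1^{-3}W^{-2}$.

\begin{theoremA}[Long-term behaviour of the fluid-ball system]\label{thm:B}\mbox{}\\
Assume $\kappa_1,\dots,\kappa_{d-1}>0$. Every solution of \eqref{eq:FB} satisfies
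\[
\rE(t)=O(t^{-2\gamma_*}),\qquad |G(t)-e_d|=O(t^{-\gamma_*}),\qquad \rK(t)=O(t^{-2\gamma_*-1}).
\]
More precisely, the following holds.
\begin{enumerate}[(i)]
\item If $d=3$, or if $d=2$ and $\gamma<\frac32$, then $\xi:=\lim_{t\to\infty}t^\gamma X(t)$ exists. In the remaining case $X(t)=o(t^{-1})$.
\item The limit $\rE_\infty:=\lim_{t\to\infty}t^{2\gamma_*}\rE(t)$ exists, and
\[
\rE_\infty=
\begin{cases}
\frac W2\sum_j\frac{\kappa_j}{k_j}\xi_j^2,& d=3,\text{ or } d=2\text{ and }\gamma<1,\\[2pt]
Wh_\infty+\frac W2\frac{\kappa_1}{k_1}\xi^2,& d=2\text{ and }\gamma=1,\\[2pt]
Wh_\infty,& d=2\text{ and }\gamma>1 .
\end{cases}
\]
\item Let $d=3$. Either $t^{\gamma_j}X(t)$ has a nonzero limit for some $j$, or $\rE(t)$ decays faster than every power of $t$.
\end{enumerate}
\end{theoremA}

The exponents do not depend on the viscosity, the gravity or the densities. They cannot be improved.

\begin{theoremA}[Optimality]\label{thm:C}\mbox{}\\
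Assume $\kappa_1,\dots,\kappa_{d-1}>0$. If $d=2$ and $\gamma\ge1$, then $\rE_\infty>0$ for every solution. If $d=3$, or if $d=2$ and $\gamma<\frac32$, there is a nonempty open set of initial data for which every solution has $\xi\ne0$. This set contains data of arbitrarily small energy. Finally, whenever $\rE_\infty>0$,
\[
c\,t^{-2\gamma_*}\le\int_t^{2t}\|\nabla u(s)\|_{\rL^2(\Omega)}^2\dd s\le C\,t^{-2\gamma_*}\qquad\text{for large }t .
\]
\end{theoremA}

Here ``open'' refers to the relative topology of the admissible data in $\cG\times\rL^2(\Omega)$. One cannot expect $\xi\neq0$ for all data, since a solution which is symmetric about a vertical axis has $X\equiv0$.

\subsection{Main challenges, new contributions and open problems}

The limit of the solution lies on the boundary of the phase space, so there is no linearisation to work with. Convection and inertia rule out a gradient structure. In \cite{Bin:26} similar obstacles are overcome by a nonlinear Poincar\'e inequality, which bounds a power of the energy by the dissipation. For \eqref{eq:FB} no such inequality holds on the phase space: a ball at rest above the bottom has $\rD=0$ and $\rE>0$. We replace it by two equations for the centre of the ball, whose errors are controlled by the dissipation alone.

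The sliding friction of the ball grows linearly in time, and therefore its \emph{constant} determines the \emph{exponent} of the decay. Estimates up to constants would not give Theorem~\ref{thm:B}. We need the exact leading terms of the normal and of the tangential friction, near a curved wall and for weak solutions. These coefficients are classical at the formal level \cite{Bre:61,GCB:67,Cox:74,JO:81}. The idea of testing the momentum equation with a lubrication flow is taken from \cite{Hil:07,HT:09,GVH:10}, and bounds for the velocity of the body in terms of the gap go back to Starovoitov \cite{Sta:04}. Our contribution is the closed system of Proposition~\ref{prop:reduced} and its asymptotic analysis.

Several questions remain open. We do not know whether the data with $\xi\ne0$ are dense, or whether $G(t)$ converges for every degenerate bottom. We do not claim that the rate for $\rK$ is optimal. Bodies of other shapes and rest states with several contacts are not treated.

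\subsection{A toy example and the main ideas of the proof}

Let $Y$ be the function of the gap defined in \eqref{eq:IRY} below. It is comparable to $h^{-1/2}$ for $d=2$ and to $\log(1/h)$ for $d=3$. If inertia is neglected, lubrication theory gives near the lowest point
\begin{equation}\label{eq:toy}
\dot Y=W,\qquad Y\dot X=-W\Gamma X,\qquad \Gamma:=\operatorname{diag}(\gamma_1,\dots,\gamma_{d-1}).
\end{equation}
The same quantity $Y$ is the primitive of the normal friction and the size of the sliding friction. After a shift of time we have $Y=Wt$, hence $t\dot X=-\Gamma X$ and $X_j=\xi_jt^{-\gamma_j}$. For $d=2$ and $X=0$ the energy is $Wh$, and \eqref{eq:toy} becomes $\dot\rE=-c\,\rE^{3/2}$. This is the law found in \cite{Bin:26}. There the coupling becomes too weak at equilibrium, whereas here it becomes too strong.

We show that every solution of \eqref{eq:FB} satisfies \eqref{eq:toy} up to errors in terms of $\rD$. Then we follow the plan of \cite{Bin:26}. Integrability of the dissipation drives the solution into a trapping region. In this region a differential inequality gives a first polynomial rate, which is not optimal. This rate improves the error terms, and a bootstrap yields the optimal one.

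\subsection{Structure of the article}

Section~\ref{sec:prelim} fixes the notion of solution and the geometry of the gap. In Section~\ref{sec:dynamics} we derive the equations for the centre. In Section~\ref{sec:asymptotics} we prove Theorem~\ref{thm:A}, construct the trapping region, and prove Theorems~\ref{thm:B} and~\ref{thm:C}. We close with two examples.

\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, constants depend only on $\Omega$, $\nu$, $\rho_s$ and $g$. We write $a\asymp b$ if $ca\le b\le Ca$.

\subsection{Weak solutions}

For $G\in\cG$ let $\cV(G)$ be the space of solenoidal fields in $\rH^1_0(\Omega;\R^d)$ which are rigid on $B(G)$. For $v\in\cV(G)$, the value $v(G)$ is the translation velocity of the rigid part. Admissible data consist of $G_0\in\cG$ and a solenoidal field $u_0\in\rL^2(\Omega)$ which is tangent to $\partial\Omega$ and rigid on $B(G_0)$. Their energy is denoted by $\rE_0$.

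\begin{defn}\label{def:weak}
A \emph{solution} of \eqref{eq:FB} consists of a locally Lipschitz curve $G\colon[0,T_*)\to\cG$ and a field $u\in\rL^\infty_{\rm loc}([0,T_*);\rL^2)\cap\rL^2_{\rm loc}([0,T_*);\rH^1_0)$ with the following properties.
\begin{enumerate}[(a)]
\item $u(t)\in\cV(G(t))$ and $\dot G=u(t,G)$ for a.e.\ $t$. Moreover $G(0)=G_0$, and $u$ attains $u_0$ weakly.
\item If $\phi$ is locally Lipschitz on $\mathcal J\times\overline\Omega$ for an open interval $\mathcal J\subset(0,T_*)$, and $\phi(t)\in\cV(G(t))$, then in $\mathcal D'(\mathcal J)$
\begin{equation}\label{eq:weak}
\frac{\mathrm d}{\mathrm dt}\int_\Omega\rho u\cdot\phi=\int_\Omega\rho u\cdot(\partial_t\phi+u\cdot\nabla\phi)-\nu\int_\Omega\nabla u:\nabla\phi-We_d\cdot\phi(t,G).
\end{equation}
\item $\rE(t)+\int_s^t\rD\le\rE(s)$ for a.e.\ $s<t$, and $\rE(t)+\int_0^t\rD\le\rE_0$ for a.e.\ $t$.
\item Either $T_*=\infty$, in which case the solution is \emph{global}, or $\liminf_{t\to T_*}h(G(t))=0$.
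\end{enumerate}
\end{defn}

This is the usual weak formulation before the first collision, with the strong energy inequality; see \cite{CST:00,GLS:00,SST:02,Fei:03} for the existence theory. In \eqref{eq:weak} we have used that solenoidal fields in $\rH^1_0$ have mean zero and satisfy $\int\nabla u^\top:\nabla\phi=0$. Our results apply to every such solution, and uniqueness is not needed.

By (c), $\rE$ agrees a.e.\ with a nonincreasing right-continuous function. We always use this representative, and the corresponding one of $\rK$. Then
\begin{equation}\label{eq:energy}
\dot\rE\le-\rD\ \text{ in the sense of measures},\qquad \rE(0)\le\rE_0,\qquad \rK+|\dot G|^2\le C\,\rD\ \text{ a.e.}
\end{equation}
The last bound is Poincar\'e's inequality. Differential inequalities involving $\rK$ are understood in the same sense.

\subsection{The gap}

Blaschke's rolling theorem \cite[Section 3.2]{Sch:14} states that a smooth convex body with principal curvatures at most $1/r_0$ contains all its inner tangent balls of radius $r_0$. By \eqref{eq:Omega} we may take $r_0>1$. Hence, if $h_0>0$ is small, every $G$ with $0\le h\le h_0$ has a unique nearest point $q\in\partial\Omega$, and
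\[
G=q+(1+h)n,
\]
where $n$ is the inner normal at $q$. The quantities $h,q,n,k$ are smooth in $G$, we have $\nabla h=n$, and $q$ is constant in the direction $n$. Let $P:=\mathrm{Id}-n\otimes n$. We set $kn:=0$, while $k^{-1}$ and $\det k$ refer to the tangent space.

We use the coordinates $y:=P(x-q)$ and $z:=n\cdot(x-q)$. For $|y|<r_1$, with $r_1$ small and fixed, the wall is a graph $z=z_-(y)$, and the near side of the ball is $z=z_+(y):=h+1-\sqrt{1-|y|^2}$. Put
\[
\cZ:=\{|y|<r_1,\ z_-<z<z_+\},\qquad H:=z_+-z_-,\qquad H_0:=h+\tfrac12\,y\cdot ky .
\]
By Taylor's formula,
\begin{equation}\label{eq:H}
H=H_0+O(|y|^3)\asymp h+|y|^2,\qquad \nabla H=ky+O(|y|^2),\qquad \nabla z_+=k^{-1}\nabla H+O(|y|^2).
\end{equation}
We define
\begin{equation}\label{eq:IRY}
I:=\begin{cases}\pi\sqrt{2/(kh)},&d=2,\\ 2\pi(\det k)^{-1/2}\log(1/h),&d=3,\end{cases}
\qquad R:=-\partial_hI,\qquad Y:=\frac{6\nu I}{\tr k}.
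\end{equation}
Further, let $\Lambda:=\log(1/h)$ for $d=2$ and $\Lambda:=1$ for $d=3$. For small $h_0$ we have
\begin{equation}\label{eq:sizes}
1\le\Lambda^2\le CI\le C'\sqrt R .
\end{equation}

Fix a smooth cut-off $0\le\chi(y)\le1$, supported in $|y|<r_1$ and equal to $1$ for $|y|\le r_1/2$. Integrals in $y$ are taken over $|y|<r_1$. Then
\begin{equation}\label{eq:integrals}
\begin{gathered}
\int\frac\chi H=I+O(\Lambda),\qquad \int\frac{\chi}{H^2}=R+O(\sqrt{IR}),\qquad \int\frac{\chi}{H^2}\asymp R,\\
\int\Bigl(\frac{|y|}{H}+\frac{|y|^3}{H^2}\Bigr)\le C\Lambda,\qquad
\Bigl|\int\frac{\chi\,y}{H^2}\Bigr|+\Bigl|\int\frac{\chi\nabla z_+}{H^2}\Bigr|\le CI .
\end{gathered}
\end{equation}
Indeed, direct integration gives the third and fourth relations, as well as $\int\chi H_0^{-1}=I+O(1)$ and $\int\chi H_0^{-2}=R+O(1)$. Replacing $H_0$ by $H$ costs $C\int|y|^3H^{-2}$ and $C\int H^{-3/2}\le C\sqrt{IR}$, respectively. For the last relation, write $y$ and $\nabla z_+$ as $k^{-1}\nabla H+O(|y|^2)$ and integrate by parts.

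\section{Dynamics}\label{sec:dynamics}

In this section $0<h\le h_0$. We derive the counterpart of \eqref{eq:toy} for solutions of \eqref{eq:FB}.

\subsection{Test fields}

Fix a smooth function $\varphi$ on $\overline\Omega$ which is positive in $\Omega$ and equals $\dist(\cdot,\partial\Omega)$ near $\partial\Omega$. We may assume that this identity holds on $\cZ$. Put
\[
\psi:=\tfrac12(|x-G|^2-1),\qquad \lambda:=\varphi+\psi,\qquad
\sigma:=\varphi/\lambda\ \text{ in }F(G),\qquad \sigma:=1\ \text{ in }\overline{B(G)} .
\]
The field $\nabla\varphi$ has unit length on $\cZ$ and equals $n$ at $q$. Hence $\partial_z\varphi=1+O(H)$ on $\cZ$. Also $\partial_z\psi=z-1-h=-1+O(H)$ there. Integrating in $z$ and writing $\zeta:=z-z_-$, we obtain
\begin{equation}\label{eq:lambda}
\lambda=H(1+O(H)),\qquad \sigma=\zeta/H+O(H),\qquad \partial_z\lambda=O(\lambda)\qquad\text{on }\cZ .
\end{equation}
On the part of $F(G)$ outside $\cZ\cap\{|y|<r_1/2\}$ we have $\lambda\asymp1$. This follows by compactness, since the ball can touch the wall only at $q$. Consequently,
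\begin{equation}\label{eq:weights}
\int_{F(G)}\lambda^{-1}\le C,\qquad \int_{F(G)}\lambda^{-2}\le CI .
\end{equation}

Given tangent vectors $\Phi(x,G)$ and $U(G)$, we set
\[
\Psi:=(3\sigma^2-2\sigma^3)\,\Phi-\sigma^2\psi\,U,\qquad w:=\partial_z\Psi-(\dv_y\Psi)\,n .
\]
To $w$ we associate an exponent $s$, a pressure $p(y)$, and the shear
\[
\Sigma:=\frac{\chi U}{H}+\Bigl(\zeta-\frac H2\Bigr)\nabla p\qquad\text{on }\cZ .
\]
We need two choices. The \emph{normal field} $w_0$ is given by
\[
\Phi=-\frac{ky}{\tr k},\qquad U=0,\qquad p=-\frac{6\chi}{H^2\tr k},\qquad s=\frac12 .
\]
Let $A=A(G)$ be a tangent vector, smooth up to $h=0$, and let $\ell:=\frac16(2k+\tr k)A$. The \emph{sliding field} $w_A$ is given by
\[
\Phi=\frac{H_0A+(A\cdot y)ky}{6}+\frac{(z-h)^2}{2}\,\ell,\qquad U=\frac A2,\qquad p=\frac{\chi\,A\cdot y}{H^2},\qquad s=1 .
\]
For fixed $G$ it is linear in $A$. The constants below may depend on the $C^2$-norm of $A$.

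\begin{lem}[Properties of the test fields]\label{lem:fields}
Let $w$ be $w_0$ or $w_A$. Then $w$ is locally Lipschitz in $(x,G)$ and $w(\cdot,G)\in\cV(G)$. At the centre, $w_0=n$ and $w_A=\ell$. On $B(G)$, the field $w$ and its first derivatives in $(x,G)$ are bounded. On $F(G)$ we have
\begin{equation}\label{eq:wbounds}
|w|\le C\lambda^{s-1},\qquad |\nabla_xw|+|\nabla_Gw|\le C\lambda^{s-2},\qquad
|\nabla_xw-\mathbf 1_\cZ\,\Sigma\otimes n|\le C\lambda^{s-3/2}.
\end{equation}
\end{lem}

\begin{proof}
The field $w$ is solenoidal by construction. The potential $\Psi$ vanishes to second order on $\partial\Omega$. It equals $\Phi-\psi U$ in the ball, and outside the ball it differs from this polynomial by $\psi^2$ times a smooth function. So $w$ is locally Lipschitz and vanishes on $\partial\Omega$. In the ball, $w_0=n$. For the sliding field we have $\dv_y\Phi=\ell\cdot y$, and therefore
\[
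w_A=U+(z-h)(\ell-U)-\bigl((\ell-U)\cdot y\bigr)n\qquad\text{in }B(G).
\]
This is a rigid field with value $\ell$ at the centre.

We say that a function $f$ on $F(G)$ has \emph{order} $s$ if
\[
|\nabla_y^i\partial_z^jf|\le C\lambda^{s-i/2-j}\quad\text{and}\quad|\nabla_x^i\nabla_G^jf|\le C\lambda^{s-i-j}\qquad\text{for }i+j\le2 .
\]
The functions $\varphi,\psi,\lambda,z,h$ are smooth and $O(\lambda)$, and their $y$-gradients are $O(\lambda^{1/2})$. So they have order $1$. Likewise $y$ has order $\frac12$, and smooth functions of $G$ have order $0$. Orders add under multiplication, and $1/\lambda$ has order $-1$. Hence $\sigma$ has order $0$ and $\Psi$ has order $s$. This proves the first two bounds in \eqref{eq:wbounds}, and it shows that
\[
|\nabla_xw-\partial_z^2\Psi\otimes n|\le C\lambda^{s-3/2}.
\]

It remains to compare $\partial_z^2\Psi$ with $\Sigma$ on $\cZ\cap\{|y|<r_1/2\}$. There \eqref{eq:lambda} gives $\partial_z\sigma=\lambda^{-1}+O(1)$ and $\partial_z^2\sigma=O(\lambda^{-1})$. Moreover $-\sigma^2\psi=(\sigma^3-\sigma^2)\lambda$ and $\partial_z\Phi=O(\lambda)$. Thus
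\[
\partial_z^2\Psi=(6-12\sigma)\frac{\Phi}{\lambda^2}+(6\sigma-2)\frac U\lambda+O(\lambda^{s-1}).
\]
For both fields, \eqref{eq:H} shows that
\[
\Phi=\tfrac12HU-\tfrac1{12}H^3\nabla p+O(\lambda^{s+1/2}).
\]
Inserting this and \eqref{eq:lambda} yields $\partial_z^2\Psi=\Sigma+O(\lambda^{s-3/2})$.
\end{proof}

\subsection{The friction of the film}

The next lemma concerns arbitrary fields in $\cV(G)$. They need not solve any equation.

\begin{lem}[Resistance formulas]\label{lem:resistance}
Let $v\in\cV(G)$ and $N:=\|\nabla v\|_{\rL^2(\Omega)}$. Write $v(G)=a+a_0n$ with $a\cdot n=0$. Then
\begin{gather}
|a_0|\le CR^{-1/2}N,\qquad |a|\le CI^{-1/2}N,\label{eq:velocity}\\
\int_\Omega\nabla v:\nabla w_0=\frac{6R}{\tr k}\,a_0+O(\sqrt I\,N),\qquad
\int_\Omega\nabla v:\nabla w_A=I\,A\cdot k^{-1}a+O(N).\label{eq:resistance}
\end{gather}
\end{lem}

\begin{proof}
In the ball we have $v=v(G)+\Theta(x-G)$ with a skew matrix $\Theta$. Poincar\'e's inequality gives $|v(G)|+|\Theta|\le CN$. Put
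\[
b:=Pv(G-n),\qquad V(y):=Pv(y,z_+(y)),\qquad Q(y):=\int_{z_-}^{z_+}Pv\dd z .
\]
Since $P\Theta P$ has zero trace, and since rotations are tangent to the sphere, we have
\begin{equation}\label{eq:flux}
|V-b|+|\dv V|\le C|\Theta||y|,\qquad \dv Q=a\cdot\nabla z_+-a_0 .
\end{equation}
The second identity uses $\dv v=0$ and $v=0$ on the wall.

Let $\mathcal M:=\int_\cZ\partial_z(Pv)\cdot\Sigma$. We denote it by $\mathcal M_0$ or $\mathcal M_A$ according to the field. By \eqref{eq:wbounds} and \eqref{eq:weights},
\begin{equation}\label{eq:Mapprox}
\int_\Omega\nabla v:\nabla w_0=\mathcal M_0+O(\sqrt I\,N),\qquad \int_\Omega\nabla v:\nabla w_A=\mathcal M_A+O(N).
\end{equation}
Since $|\Sigma|\le CH^{s-2}$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:Mbound}
|\mathcal M_0|\le C\sqrt R\,N,\qquad |\mathcal M_A|\le C\sqrt I\,N .
\end{equation}
Integrating by parts, first in $z$ and then in $y$, we find
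\begin{equation}\label{eq:M}
\begin{aligned}
\mathcal M&=\int\frac{\chi\,U\cdot V}{H}+\nabla p\cdot\Bigl(\frac{HV}{2}-Q\Bigr)\dd y\\
&=\int\frac{\chi\,U\cdot V}{H}+p\Bigl(a\cdot\nabla z_+-a_0-\frac12\nabla H\cdot V-\frac H2\dv V\Bigr)\dd y .
\end{aligned}
\end{equation}

\emph{The normal field.} We use $\int\chi H^{-2}\nabla H\cdot V=\int H^{-1}\dv(\chi V)$. By \eqref{eq:flux} and \eqref{eq:integrals}, the two terms of \eqref{eq:M} which contain $p$ and $V$ are $O(\Lambda N)$. Therefore
\begin{equation}\label{eq:M0}
\mathcal M_0=\frac{6a_0}{\tr k}\int\frac{\chi}{H^2}+O(I|a|+\Lambda N).
\end{equation}
With \eqref{eq:Mbound}, \eqref{eq:sizes} and $|a|\le CN$, this gives the bound for $a_0$.

\emph{The sliding field.} Let $I':=\int\chi/H$. The first term of \eqref{eq:M} is $\frac12I'A\cdot b+O(\Lambda|\Theta|)$. By \eqref{eq:integrals}, the term containing $a_0$ is $O(I|a_0|)=O(N)$. The other terms in the bracket add up to
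\[
(k^{-1}a-\tfrac12b)\cdot\nabla H+O\bigl((|a|+|\Theta|)(|y|^2+H|y|)\bigr).
\]
An integration by parts gives $\int p\,\nabla H=I'A+O(1)$. The contributions of $b$ cancel, which is the reason for the choice $U=A/2$. Since $I'=I+O(\Lambda)$, we arrive at
\begin{equation}\label{eq:MA}
\mathcal M_A=I\,A\cdot k^{-1}a+O\bigl(N+\Lambda(|a|+|\Theta|)\bigr).
\end{equation}
This holds at the given $G$, uniformly for bounded $A$. If $a\ne0$, we take $A=ka/|a|$. Then \eqref{eq:Mbound} and \eqref{eq:sizes} give the bound for $a$.

We claim that $\Lambda(|a|+|\Theta|)\le CN$. This is clear for $d=3$. For $d=2$ we use $|V|^2\le H\int|\partial_zv|^2\dd z$ and \eqref{eq:flux} to obtain
\[
I|b|^2\le CN^2+C|\Theta|^2\int\frac{|y|^2}{H}\le CN^2 .
\]
In the plane $|\Theta|\le C|a-b|$, so $|a|+|\Theta|\le CI^{-1/2}N$ and the claim follows.

Now \eqref{eq:MA} and \eqref{eq:Mapprox} give the second formula in \eqref{eq:resistance}. The first follows from \eqref{eq:M0}, \eqref{eq:integrals}, \eqref{eq:velocity} and \eqref{eq:Mapprox}.
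\end{proof}

\subsection{The reduced equations}

Let $\sM:=k+2k^2/\tr k$. This symmetric matrix vanishes on $n$ and is positive definite on the tangent space.

\begin{prop}[Equations for the centre]\label{prop:reduced}
Consider a solution on a time interval on which $h\le h_0$. There are locally absolutely continuous functions $m_0$ and $m$, with values in $\R$ and $\R^d$, such that $|m_0|+|m|\le C\sqrt\rK$ and, almost everywhere,
\begin{gather}
|\dot h|\le C\sqrt{\rD/R},\qquad |P\dot G|\le C\sqrt{\rD/Y},\label{eq:speed}\\
\dot Y-\dot m_0=Wn_d+O(\sqrt{Y\rD}+\rD),\label{eq:normal}\\
Y\dot G+\dot m=-W\sM e_d+O(\sqrt\rD+\rD).\label{eq:sliding}
\end{gather}
\end{prop}

\begin{proof}
The bounds \eqref{eq:speed} are \eqref{eq:velocity} for $v=u(t)$. We test \eqref{eq:weak} with $\phi=w(x,G(t))$. By \eqref{eq:wbounds} and \eqref{eq:weights}, $\|w\|_{\rL^2}\le C$. Since $\lambda\ge c\dist(\cdot,\partial\Omega)$ on $F(G)$, Hardy's inequality gives $\|u/\lambda\|_{\rL^2(F(G))}\le C\sqrt\rD$. Together with \eqref{eq:energy}, this yields
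\begin{equation}\label{eq:inertia}
\Bigl|\int_\Omega\rho u\cdot(\partial_t\phi+u\cdot\nabla\phi)\Bigr|
\le C\,\rD+C\int_{F(G)}\frac{|\dot G||u|+|u|^2}{\lambda^{3/2}}\le C\,\rD .
\end{equation}
Hence $\int\rho u\cdot\phi$ has a locally absolutely continuous representative. It is bounded by $C\sqrt\rK$ almost everywhere, and so everywhere by right-continuity.

For $w=w_0$ we call this function $m_0$. As $|\dot q|\le C|P\dot G|$, we have
\[
\dot Y=-\frac{6\nu R}{\tr k}\,\dot h+O(Y|P\dot G|)=-\frac{6\nu R}{\tr k}\,\dot h+O(\sqrt{Y\rD}).
\]
So \eqref{eq:weak} and \eqref{eq:resistance} give \eqref{eq:normal}.

For $w=w_A$ with $A=6ke_i/\tr k$ we call the function $m_i$. Then $\ell=\sM e_i$, and
\[
\nu I\,A\cdot k^{-1}P\dot G=Ye_i\cdot P\dot G=Y\dot G_i+O(\sqrt\rD),
\]
because $Y|\dot h|\le C\sqrt\rD$ by \eqref{eq:sizes}. This proves \eqref{eq:sliding}.
\end{proof}

\section{Asymptotics}\label{sec:asymptotics}

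\subsection{Global a-priori estimates}

In this subsection constants may also depend on the initial data.

\begin{lem}[Growth of the friction]\label{lem:growth}
Every solution is global, and $Y(t)\le C(1+t)$ whenever $h(t)\le h_0$. Moreover, $\rK(t)\to0$ and $G_d(t)$ converges.
\end{lem}

\begin{proof}
By \eqref{eq:energy}, $\rK\le\rE_0$ and $\int_0^{T_*}\rD\le\rE_0$. Let $h(t)\le h_0$, and let $[s,t]$ be the largest interval ending at $t$ on which $h\le h_0$. Then $s=0$ or $h(s)=h_0$, so $Y(s)\le C$. By \eqref{eq:normal}, the number $Y^*:=\max_{[s,t]}Y$ satisfies
\[
Y^*\le C(1+t)+C\sqrt{Y^*\,t\,\rE_0}.
\]
Hence $Y^*\le C(1+t)$. In particular, $h$ is bounded from below on bounded time intervals, and $T_*=\infty$.

Next, \eqref{eq:energy} gives $\dot\rK\le C\sqrt\rD$ and $\rK\le C\rD$. Averaging over the starting time in $[t-1,t]$, we get $\rK(t)\le C\int_{t-1}^t(\rD+\sqrt\rD)\to0$. Since $\rE$ is monotone, $G_d$ converges.
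\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $G^+:=\max_{\overline\cG}G_d$ and $G^\infty:=\lim G_d(t)\in[1,G^+]$. As $\rD$ is integrable, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:littleo}
\int_0^t\bigl(\sqrt{(1+s)\rD}+\rD\bigr)\dd s=o(t).
\end{equation}

Suppose first that $1<G^\infty<G^+$. Choose $h_1\le h_0$ with $3h_1<\min\{G^\infty-1,G^+-G^\infty\}$. Let $0\le\theta(h)\le1$ be smooth, equal to $1$ for $h\le h_1/2$ and to $0$ for $h\ge h_1$. Let $\tilde w$ be a smooth solenoidal field which equals $e_d$ on $B(0)$ and is supported in $|x|<1+h_1/4$. We test \eqref{eq:weak} with
\[
\phi=\theta(h)\,w_A(x,G)+(1-\theta(h))\,\tilde w(x-G),\qquad A=6ke_d/\tr k .
\]
Then $e_d\cdot\phi(t,G)=\theta\,e_d\cdot\sM e_d+1-\theta$. This vanishes only if $h\le h_1$ and $n=\pm e_d$. By convexity, in that case $G_d=1+h$ or $G_d=G^+-h$. This is impossible if $|G_d-G^\infty|\le h_1$. By compactness, $e_d\cdot\phi(t,G)\ge c>0$ for large $t$.

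On the other hand, $\|\nabla\phi\|_{\rL^2}^2\le C(1+t)$ by \eqref{eq:wbounds}, \eqref{eq:weights} and Lemma~\ref{lem:growth}. The estimate \eqref{eq:inertia} holds for $\phi$ as well, and $\int\rho u\cdot\phi$ is bounded. Integrating \eqref{eq:weak} in time and using \eqref{eq:littleo}, we obtain $ct\le o(t)$, a contradiction.

Thus $G^\infty\in\{1,G^+\}$. In both cases $h\to0$. If $G^\infty=G^+$, then $n\to-e_d$. Now \eqref{eq:normal} and \eqref{eq:littleo} give $Y(t)=-Wt+o(t)$, which contradicts $Y>0$. Therefore $G^\infty=1$, and so $\rE\to0$ and $n\to e_d$. The same argument now gives $Y(t)=Wt+o(t)$. By \eqref{eq:IRY}, this is the claim.
\end{proof}

\subsection{Trapping region}

From now on $\kappa_1,\dots,\kappa_{d-1}>0$, and we use the coordinates of Theorem~\ref{thm:B}. Near the origin,
\[
q_d=\tfrac12\sum_j\kappa_jq_j^2+O(|q|^3),\qquad n_j=-\kappa_jq_j+O(|q|^2)\quad(j<d).
\]
From $G=q+(1+h)n$ we get $q_j=X_j/k_j+O(|X|^2+h|X|)$. It follows that, for $G$ near $e_d$,
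\begin{equation}\label{eq:expansion}
\begin{gathered}
G_d-1=h+\frac12\sum_j\frac{\kappa_j}{k_j}X_j^2+O(|X|^3+h|X|^2),\\
1-n_d\le|Pe_d|^2\le C|X|^2,\qquad (\sM e_d)_j=\gamma_jX_j+O(|X|^2+h|X|)\quad(j<d).
\end{gathered}
\end{equation}
The sets $\{G\in\overline\cG\colon G_d\le1+\varepsilon\}$ shrink to $\{e_d\}$ as $\varepsilon\to0$. So if $\rE$ is small at one time, then \eqref{eq:expansion} applies at all later times, and
\begin{equation}\label{eq:equiv}
\rE\asymp\rK+h+|X|^2 .
\end{equation}
By Theorem~\ref{thm:A}, every solution reaches such a time $t_0$. The system is autonomous, so we may translate time to achieve $Wt_0=Y(t_0)$. We put
\[
\delta:=\rE(t_0)^{1/2}+t_0^{-1}.
\]
By \eqref{eq:equiv} and \eqref{eq:IRY}, $\delta$ is small when $\rE(t_0)$ is small. Let $m'$ be the horizontal part of $m$, and define
\[
Z:=X+\frac{m'}{Wt},\qquad \mu:=t^{-1/2}+\Bigl|\frac{Y}{Wt}-1\Bigr| .
\]
Note that $|Z-X|\le C\sqrt\rK/t$. In the next three statements the constants do not depend on the solution or on $t_0$.

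\begin{prop}[Estimates in the trapping region]\label{prop:trapping}
If $\delta$ is sufficiently small, then for $t\ge t_0$ we have $\mu\le C\sqrt\delta$ and
\begin{gather}
h+t/R\le C\delta^2(t_0/t)^{2\gamma_*},\label{eq:hR}\\
\dot\rK+\tfrac12\rD\le C\bigl(|X|^2/t+1/R\bigr),\label{eq:kinetic}\\
t\dot Z+\Gamma Z=\mathcal F,\qquad|\mathcal F|\le C\bigl(\mu\sqrt{t\rD}+\rD+|X|^2+h|X|\bigr).\label{eq:Z}
\end{gather}
\end{prop}

\begin{proof}
We have $\int_{t_0}^\infty\rD\le\delta^2$. Integrating \eqref{eq:normal} and using \eqref{eq:expansion} gives
\begin{equation}\label{eq:Yerror}
|Y(t)-Wt|\le C\delta+C\int_{t_0}^t\bigl(\rE+\sqrt{Y\rD}\bigr)\dd s .
\end{equation}
As in Lemma~\ref{lem:growth}, this implies $Y\le Ct$. Inserting this bound again yields $|Y-Wt|\le C\delta t$. Since $t^{-1}\le\delta$, we get $\mu\le C\sqrt\delta$ and $Y\asymp t$.

For $d=2$ it follows that $h+t/R\le Ct^{-2}$. For $d=3$ it follows that $h+t/R\le Cte^{-ct}\le Ct^{-2-2\gamma}$. Both imply \eqref{eq:hR}.

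By \eqref{eq:speed} and \eqref{eq:expansion},
\[
|\dot G_d|\le|Pe_d||P\dot G|+|\dot h|\le C\sqrt\rD\,\bigl(|X|t^{-1/2}+R^{-1/2}\bigr).
\]
Since $\dot\rK\le-\rD-W\dot G_d$, Young's inequality gives \eqref{eq:kinetic}.

Finally, $|\dot X|\le C\sqrt{\rD/t}$, and hence $|Y-Wt||\dot X|\le C\mu\sqrt{t\rD}$. The horizontal part of \eqref{eq:sliding} therefore reads
\[
Wt\dot X+\dot m'=-W\Gamma X+O\bigl(\mu\sqrt{t\rD}+\rD+|X|^2+h|X|\bigr).
\]
Passing from $X$ to $Z$ produces terms of size $|m|/t\le C\sqrt\rD\le C\mu\sqrt{t\rD}$. This proves \eqref{eq:Z}.
\end{proof}

\subsection{Convergence to equilibrium and optimal convergence rate}

We first prove a rate with an arbitrarily small loss.

\begin{lem}[Polynomial convergence rate]\label{lem:first}
Let $0<\alpha<\gamma_*$. If $\delta$ is sufficiently small, depending on $\alpha$, then
\[
\rE(t)\le C_\alpha\,\delta^2(t_0/t)^{2\alpha}\qquad\text{for }t\ge t_0 .
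\]
\end{lem}

\begin{proof}
We have $|X|+|Z|+h\le C\delta$ and $t^{-1}\le\delta$. Moreover, $|X|\le|Z|+C\sqrt\rD/t$ almost everywhere. By \eqref{eq:Z} and Young's inequality,
\[
\frac{\mathrm d}{\mathrm dt}|Z|^2\le-\frac{2\gamma-C\sqrt\delta}{t}|Z|^2+C\sqrt\delta\,\rD .
\]
Let $\mathcal L:=|Z|^2+\eta\rK$ with $0<\eta<1$. Adding $\eta$ times \eqref{eq:kinetic} gives
\[
\dot{\mathcal L}\le-\frac{2\gamma-C\eta-C\sqrt\delta}{t}|Z|^2-\Bigl(\frac\eta2-C\sqrt\delta\Bigr)\rD+\frac CR .
\]
We choose $\eta$ with $C\eta\le\gamma-\alpha$, and then $\delta$ small. Since $\rD\ge c\rK$ and $t^{-1}\le\delta$, we obtain
\[
\dot{\mathcal L}+\frac{2\alpha}{t}\mathcal L\le\frac CR\le\frac{C\delta^2}{t}\Bigl(\frac{t_0}{t}\Bigr)^{2\gamma_*},
\]
where the last step is \eqref{eq:hR}. We multiply by $t^{2\alpha}$ and integrate. As $\alpha<\gamma_*$ and $\mathcal L(t_0)\le C\delta^2$, this gives $\mathcal L\le C_\alpha\delta^2(t_0/t)^{2\alpha}$. The claim follows from \eqref{eq:equiv} and \eqref{eq:hR}.
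\end{proof}

A rate for the energy is also a rate for the tail of the dissipation. This improves the error term in \eqref{eq:Z}.

\begin{lem}[Bootstrap]\label{lem:bootstrap}
In the situation of Proposition~\ref{prop:trapping}, suppose that $\rE(t)\le M\delta^2(t_0/t)^{2\alpha}$ for $t\ge t_0$, with some $\alpha,M>0$. Put $\beta:=\alpha+\min\{\alpha,\frac12\}$. If $\gamma_j\ge\beta$, then $X_j(t)=O(t^{-\beta}\log t)$. If $\gamma_j<\beta$, there is $\eta_j\in\R$ such that
\begin{equation}\label{eq:profile}
X_j(t)=\eta_jt^{-\gamma_j}+O(t^{-\beta}),\qquad |t_0^{-\gamma_j}\eta_j-X_j(t_0)|\le C_{\alpha,M}\,\delta^{3/2}.
\end{equation}
The terms $O(\cdot)$ refer to $t\to\infty$ for fixed $t_0$.
\end{lem}

\begin{proof}
Let $\alpha':=\min\{\alpha,\frac12\}$, and let $C$ depend on $\alpha$ and $M$. For $T\ge t_0$ we have $\int_T^{2T}\rD\le\rE(T)$, and therefore
\begin{equation}\label{eq:dyadic}
\int_T^{2T}\bigl(\rE+\sqrt{t\rD}\bigr)\dd t\le C\delta\,T\,(t_0/T)^\alpha .
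\end{equation}
We insert this into \eqref{eq:Yerror} and sum over the dyadic intervals starting from $t_0$. Since $\alpha'\le\frac12$, the sum is geometric, and $|Y-Wt|\le C\delta\,t\,(t_0/t)^{\alpha'}$. Consequently $\mu\le C\sqrt\delta\,(t_0/t)^{\alpha'}$.

Now \eqref{eq:Z}, \eqref{eq:dyadic} and $|X|^2+h|X|\le C\rE$ give
\[
\int_T^{2T}|\mathcal F|\,\frac{\mathrm dt}{t}\le C\delta^{3/2}(t_0/T)^{\beta}.
\]
By variation of constants,
\[
(t/t_0)^{\gamma_j}Z_j(t)=Z_j(t_0)+\int_{t_0}^t(s/t_0)^{\gamma_j}\mathcal F_j(s)\,\frac{\mathrm ds}{s}.
\]
If $\gamma_j<\beta$, the integral converges as $t\to\infty$. It is bounded by $C\delta^{3/2}$, and its tail is $O(t^{\gamma_j-\beta})$. If $\gamma_j\ge\beta$, it is $O(t^{\gamma_j-\beta}\log t)$. This proves the claims with $Z$ in place of $X$. Finally, $|Z-X|\le C\sqrt\rE/t$. This is $O(t^{-1-\alpha})$ for large $t$, and it is at most $C\delta^2$ at $t=t_0$.
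\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We fix $\alpha<\gamma_*$ so close to $\gamma_*$ that
\begin{equation}\label{eq:choice}
\beta>\gamma\ \text{ if }d=3\text{ or }\gamma<\tfrac32,\qquad \beta>1\ \text{ otherwise}.
\end{equation}
This is possible by \eqref{eq:gamma}. By Theorem~\ref{thm:A} there is a time $t_0$ to which Lemma~\ref{lem:first} applies. The translation of time does not affect the asserted limits.

Lemma~\ref{lem:bootstrap} now gives (i), with $\xi_j=\eta_j$ if $\gamma_j=\gamma$ and $\xi_j=0$ otherwise. In particular, $X=O(t^{-\gamma_*})$. By \eqref{eq:kinetic} and \eqref{eq:hR},
\[
\dot\rK+c\rK\le Ct^{-1-2\gamma_*},\qquad\text{and hence}\qquad \rK=O(t^{-1-2\gamma_*}).
\]
By Theorem~\ref{thm:A}, $t^2h\to h_\infty$ for $d=2$, and $h$ decays exponentially for $d=3$. The expansion \eqref{eq:expansion} then gives (ii) and the bounds for $\rE$ and $G$.

For (iii), let $d=3$, and let $\alpha^*\ge\gamma$ be the supremum of all $\alpha$ with $\rE=O(t^{-2\alpha})$. Suppose that $\alpha^*<\infty$. We apply Lemma~\ref{lem:bootstrap} with a new $\alpha<\alpha^*$ such that $\beta>\alpha^*$. If all the resulting $\eta_j$ vanish, or if there are none, then $X=O(t^{-\beta'})$ for every $\beta'<\beta$. Since $h$ and $1/R$ decay exponentially, \eqref{eq:kinetic} and \eqref{eq:equiv} give $\rE=O(t^{-2\beta'})$. This contradicts the definition of $\alpha^*$. So some $\eta_j$ is nonzero. For the smallest corresponding exponent $\gamma_j$, the vector $t^{\gamma_j}X(t)$ has a nonzero limit.
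\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The first assertion follows from Theorem~\ref{thm:B}(ii).

Let $d=3$ or $\gamma<\frac32$. Fix $\alpha$ as in \eqref{eq:choice} and an index $j$ with $\gamma_j=\gamma$. For admissible data with $h(G_0)<h_0$, put
\[
\delta_0:=\rE_0^{1/2}+W/Y(G_0).
\]
Let $\delta_*>0$ be so small that the preceding results apply whenever $\delta<\delta_*$. Let $C_*$ be the constant in \eqref{eq:profile} for $M=C_\alpha$. The conditions
\[
\delta_0<\delta_*,\qquad |G_{0,j}|>C_*\,\delta_0^{3/2}
\]
define an open set of data. For a solution with such data, we take the initial time as $t_0$. Then $\delta\le\delta_0$, and \eqref{eq:profile} shows that $\xi_j\neq0$.

To see that this set is nonempty, take $u_0=0$ and $X(0)=\varepsilon e_j$. Choose the initial gap so small that $h\le\varepsilon^2$ and $Y\ge1/\varepsilon$. Then $\delta_0\le C\varepsilon$, and both conditions hold for small $\varepsilon$. These data have energy $O(\varepsilon^2)$.

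It remains to estimate the dissipation. The upper bound follows from $\int_t^{2t}\rD\le\rE(t)$. By \eqref{eq:speed} and $Y\asymp t$,
\[
|X(t)-X(2t)|^2\le C\int_t^{2t}\rD,\qquad\text{and, for }d=2,\qquad t^2|h(t)-h(2t)|^2\le C\int_t^{2t}\rD .
\]
If $\rE_\infty>0$, then by Theorem~\ref{thm:B} one of the two left-hand sides is at least $ct^{-2\gamma_*}$ for large $t$.
\end{proof}

We conclude with two classical geometries.

\begin{exa}[Round container]
Consider a ball of radius $r$ in a round container of radius $L>r$. After rescaling, $\kappa_j=r/L$. Hence $\gamma=3r/L$ for $d=2$ and $\gamma=2r/L$ for $d=3$. In the plane there is a transition at $L=3r$. For $L<3r$ the energy of every solution is asymptotic to the same multiple of $t^{-2}$. For $L>3r$ the sliding dominates on an open set of data, and the optimal rate is $t^{-6r/L}$. In space the optimal rate is always $t^{-4r/L}$, although the gap closes exponentially fast.
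\end{exa}

\begin{exa}[Flat bottom]
Suppose that $\overline\Omega\cap\{x_d=0\}$ has nonempty interior in the plane $x_d=0$. This set is convex, so the curvature of the wall vanishes on all of it. Since $\rE\to0$, the eigenvalues of $k$ on the tangent space tend to $1$ along every solution. Theorem~\ref{thm:A} then gives
\[
h(t)\sim\frac{72\pi^2\nu^2}{W^2t^2}\quad\text{for }d=2,\qquad \log\frac1{h(t)}\sim\frac{Wt}{6\pi\nu}\quad\text{for }d=3 .
\]
These are the settling laws obtained from the Stokes drag in \cite{JO:81} and \cite{Bre:61}. They therefore hold for all solutions of the full system \eqref{eq:FB}.
\end{exa}

\end{document}
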